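\documentclass[10pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,hscale=0.7,vscale=0.82]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\db}{\bar\partial}
\newcommand{\se}{\subseteq}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\evol}{\operatorname{evol}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
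\newtheorem{corollary}[definition]{Corollary}
\newtheorem*{nntheorem}{Theorem}
\newenvironment{prf}{\begin{proof}[\textbf{\upshape Proof.}]}{\end{proof}}

\begin{document}
\title{\textbf{The Oka--Grauert Principle for Principal Bundles with
Regular Fr\'echet Structure Group}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Let $X$ be a Stein manifold and $G$ a connected complex
Fr\'echet--Lie group which is regular in the sense of Milnor. We prove
that the holomorphic and the topological classification of principal
$G$-bundles over $X$ coincide. No tameness and no approximation of $G$
by Banach--Lie groups is assumed. The last section shows that none of
the hypotheses on $G$ can be omitted. In particular, there is a
Fr\'echet algebra with open unit group for which the Oka--Grauert
principle fails over the complex plane.
\\[\baselineskip]
\noindent\textbf{Keywords:} Oka principle, Stein manifolds, regular Lie
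groups, holomorphic principal bundles, Cartan's lemma, Theorem B,
Fr\'echet vector bundles, continuous inverse algebras
\end{abstract}

\begin{center}{\textbf{\Large Introduction}}\end{center}

\noindent By a theorem of Grauert \cite{Gra58}, principal bundles over a
Stein manifold with a finite-dimensional complex structure group have the
same holomorphic and topological classification. Bungart \cite{Bun68}
extended this to Banach--Lie groups in 1968. Here we settle the
corresponding problem for Fr\'echet--Lie groups. The answer involves
Milnor's regularity condition \cite{Mil84}, the standard hypothesis of
infinite-dimensional Lie theory, which asks that smooth curves in the Lie
algebra can be integrated to curves in the group.

\begin{nntheorem}
Let $X$ be a Stein manifold and $G$ a connected regular complex
Fr\'echet--Lie group. Then every continuous principal $G$-bundle over $X$
is equivalent to a holomorphic one, and every continuous equivalence
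between two holomorphic principal $G$-bundles over $X$ is homotopic to a
holomorphic equivalence.

The second assertion is false in general for connected complex
Fr\'echet--Lie groups that are not regular, and for regular ones that are
not connected.
\end{nntheorem}

The classical proofs \cite{Gra58,Car58,Bun68} rest on Cartan's lemma,
which splits a holomorphic map close to the identity into two factors. It
is obtained from the inverse function theorem or from an iteration in a
fixed norm. Beyond Banach spaces, we know of results only for special
groups. The abelian groups $E/\Gamma$ are covered by Theorem B for
functions with values in the Fr\'echet space $E$ (cf.\ \cite[Th.\
2.4]{Lem09}). Davie \cite{Dav71} and Gramsch \cite{Grm98} treat groups
attached to Fr\'echet algebras with submultiplicative seminorms, which are
projective limits of Banach algebras. In a general Fr\'echet--Lie group,
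each multiplication may cost a seminorm, and no inverse function theorem
is available. Even the linearized problem presents an obstacle. Theorem B
holds for Banach vector bundles \cite{Lei78}, but Leiterer observed that
Skoda's counterexample \cite{Sko77} to the Serre problem disproves it for
Fr\'echet vector bundles (see \cite[Sect.\ 2]{Lem09}).

Our main point is that regularity removes this obstacle. A group element
is the endpoint of the integral of a curve in the Lie algebra, and
multiplying the curve by a complex number produces an entire function. The
Taylor expansions of these functions endow every representation of $G$
with a scale of compact sets on which the transition functions of a bundle
act with a bounded loss. This loss can be absorbed by a plurisubharmonic
weight.

The paper has three sections. The first one fixes the terminology and
collects the classical estimates that we use. The second one contains the
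proof of the positive part of the theorem. Its linear part combines
H\"ormander's estimates \cite{Hor90} with the bumping method of Andreotti
and Grauert \cite{AG62} and with a decomposition of the kind used in the
splitting theory of Vogt and Wagner \cite{VW80}. Its nonlinear part follows
Cartan's induction over boxes \cite{Car58} (see \cite{Stu20} for an
abstract treatment). The passage from continuous to smooth objects is
provided by theorems of M\"uller and Wockel \cite{MW09,Woc09}. In the third
section we record two consequences and construct the counterexamples.

\section{Holomorphic Bundles and Regular Lie Groups}

This section contains the definitions and the known results on which the
proofs are based. Smoothness is understood as in \cite{Mil84}, and a smooth
map is holomorphic if its differentials are complex linear. Base manifolds
are finite-dimensional and second countable, and Fr\'echet spaces are
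complex. The phrase ``near $K$'' means ``on some open neighborhood of $K$''.

\begin{definition}[Regular Lie Group]\label{def:regular}
Let $G$ be a complex Lie group with Lie algebra $\fg$. For a smooth curve
$\gamma$ in $G$ put $\delta\gamma:=\gamma^{-1}\gamma'$, so that
\begin{equation}\label{eqn:product}
\delta(\gamma_1\gamma_2)=\Ad(\gamma_2)^{-1}\delta\gamma_1+\delta\gamma_2 .
\end{equation}
The group is \emph{regular} if each $\xi\in C^\infty([0,1],\fg)$ equals
$\delta\gamma_\xi$ for a (necessarily unique) smooth curve $\gamma_\xi$
with $\gamma_\xi(0)=1$, and if $\evol\colon\xi\mapsto\gamma_\xi(1)$ is
smooth.

In this case $\evol$ is holomorphic, because its right logarithmic
derivative at $\xi$ is the complex linear map
$\eta\mapsto\int_0^1\Ad(\gamma_\xi(t))\eta(t)\,dt$ (cf.\ \cite[Sect.\
38]{KM97}). Since $\gamma_\xi(t)=\evol(s\mapsto t\xi(ts))$, the map
$(t,\xi)\mapsto\gamma_\xi(t)$ is smooth, and holomorphic in $\xi$. A
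\emph{$G$-module} is a Fr\'echet space $F$ with a holomorphic action
$G\times F\to F$ by linear maps.
\end{definition}

\begin{remark}[Examples]
Banach--Lie groups and additive groups of Fr\'echet spaces are regular.
Regularity passes to semidirect products \cite[Sect.\ 38]{KM97} and to
groups of smooth maps on compact manifolds \cite[Th.\ I.3]{NW08}. The loss
of seminorms is visible already in $\cO(\C)\rtimes\C$, where $\C$ acts by
translations. Its adjoint representation involves the operator $d/dz$,
which has every complex number as an eigenvalue and is therefore unbounded
in each norm on $\cO(\C)$.
\end{remark}

\begin{definition}[Principal Bundles and Equivalences]
A continuous, smooth or holomorphic \emph{principal $G$-bundle} is given by
a cocycle $g_{ij}\colon U_i\cap U_j\to G$ of the respective class. An
\emph{equivalence} $P\to P'$ is an equivariant map covering the identity.
Locally it is the left multiplication by a $G$-valued function, so
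equivalences are the sections of a bundle with fiber $G$. Homotopies of
equivalences are homotopies of such sections. A \emph{holomorphic
structure} on a smooth bundle is a maximal atlas of smooth local
trivializations with holomorphic transition functions.
\end{definition}

\begin{proposition}[Smoothing]\label{prop:smoothing}
Let $M$ be a connected finite-dimensional manifold.
\begin{enumerate}
\item[\upshape(a)] {\upshape(\cite{MW09})} If $G$ is a Lie group modeled on
a locally convex space, then every continuous principal $G$-bundle over $M$
is equivalent to a smooth one.
\item[\upshape(b)] {\upshape(\cite{Woc09})} If the fiber of a locally
trivial smooth bundle over $M$ is a manifold modeled on a locally convex
space, then every continuous section is homotopic to a smooth section.
\end{enumerate}
\end{proposition}

\begin{definition}[Admissible Vector Bundle]\label{def:admissible}
Let $F$ be a $G$-module, $Z=[0,1]^l$ with $l\ge0$, and $Z_0\se Z$ a closed
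subset. Smooth maps $Z\to G$ act pointwise on the Fr\'echet space
\begin{equation}\label{eqn:E}
E:=\{v\in C^\infty(Z,F):v|_{Z_0}=0\}.
\end{equation}
We call a vector bundle with fiber $E$ over a complex manifold
\emph{admissible} if its transition functions are of the form $x\mapsto
g_{ij}(x,\cdot)$, where the maps $g_{ij}\colon(U_i\cap U_j)\times Z\to G$
are smooth and holomorphic in $x$. By the exponential law, its holomorphic
sections are locally the smooth $F$-valued functions of $(x,z)$ that are
holomorphic in $x$ and vanish for $z\in Z_0$.
\end{definition}

\begin{remark}[Stein Compacta and Boxes]
A \emph{Stein compactum} is a compact subset of a complex manifold that has
a basis of Stein open neighborhoods. From now on, the Stein manifold $X$ is
connected and embedded as a closed submanifold of some $\C^d=\R^{2d}$. A
\emph{box} $Q\se\R^{2d}$ is a product of compact intervals, and its
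dimension is the number of factors that are not points. Each set $X\cap Q$
is a Stein compactum. We exhaust $X$ by $K_0:=\emptyset$ and
$K_\nu:=X\cap[-\nu,\nu]^{2d}$ for $\nu\ge1$.
\end{remark}

\begin{remark}[Gluing and Cutting Off]\label{rem:cutoff}
Let $L_1,L_2$ be compact. Each neighborhood of $L_1\cap L_2$ contains the
intersection of suitable neighborhoods of $L_1$ and $L_2$. Hence objects
that are defined near $L_1$ and near $L_2$, and agree near $L_1\cap L_2$,
combine to an object near $L_1\cup L_2$.

Let $\sigma$ be a smooth section, or a smooth family of sections, over an
open set $U$. Let $(H_r)_{r\in[0,1]}$ be a smooth homotopy with
$H_0=\sigma$ that is defined only on a neighborhood $W\se U$ of a compact
set $K$. Take $\chi\in C_c^\infty(W,[0,1])$ with $\chi=1$ near $K$. Then
$H_{r\chi(x)}(x)$, extended by $\sigma$, is a smooth homotopy over $U$ that
agrees with $H$ near $K$. We say that it arises by \emph{cutting off} $H$.
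\end{remark}

\begin{remark}[Vector-Valued Functions]
A \emph{disk} in a Fr\'echet space $E$ is a compact absolutely convex set.
The closed absolutely convex hull of a compact set is a disk. If $B$ is a
disk, the integral of a continuous $B$-valued function against a measure of
total variation at most $C$ lies in $CB$. An $E$-valued function on an open
subset of $\C^n$ is smooth or holomorphic as soon as its compositions with
all continuous linear functionals are so (cf.\ \cite[Ch.\ I, II]{KM97}).
\end{remark}

\begin{lemma}[Classical Estimates]\label{lem:classical}
Let $W\se\C^n$ be a bounded pseudoconvex open set and $W'\Subset W$ be
open. There is a constant $C$, depending only on $W$ and $W'$, such that
the following holds for each disk $B$ in each Fr\'echet space.
\begin{enumerate}
\item[\upshape(a)] If $f$ is a smooth $\db$-closed $(0,1)$-form on $W$ with
coefficients in $B$, then $f=\db u$ on $W'$ for a smooth map $u\colon W'\to
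CB$.
\item[\upshape(b)] If $h\colon W\to B$ is holomorphic, then
$h=\sum_kc_kv_k$ on $W'$ with $v_k\in B$ and scalar holomorphic functions
$c_k$ on $W'$ that satisfy $\sum_k\|c_k\|_\infty\le C$.
\item[\upshape(c)] If $\psi$ is a bounded plurisubharmonic function and $g$
is a bounded smooth $\db$-closed scalar $(0,1)$-form on $W$, then $g=\db w$
for a smooth function $w$ with $\int_W|w|^2e^{-\psi}\le
C\int_W|g|^2e^{-\psi}$.
\end{enumerate}
\end{lemma}

\begin{prf}
(a) Choose a smoothly bounded strictly pseudoconvex open set $W''$ with
$W'\Subset W''\Subset W$. On $W''$ there is a linear solution operator for
the scalar $\db$-equation that is bounded in the supremum norms \cite[Ch.\
2]{HL84}. Its value at a point is thus obtained by integrating the
coefficients of the form against measures on $\ol{W''}$ of uniformly bounded
variation. Define $u$ by the same measures. For each continuous linear
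functional $\lambda$ we get $\db(\lambda\circ u)=\lambda\circ f$. Hence
$\lambda\circ u$ is smooth, and the claim follows.

(b) Since $\cO(W)$ is nuclear, the restriction map into the Banach space of
bounded holomorphic functions on $W'$ is nuclear. By the Hahn--Banach
theorem it has the form $h\mapsto\sum_kc_k\int h\,d\mu_k$, where
$\sum_k\|c_k\|_\infty<\infty$ and the $\mu_k$ are compactly supported
measures of variation at most $1$. The formula remains true for
vector-valued $h$, as one sees by applying functionals.

(c) This is H\"ormander's theorem \cite[Th.\ 4.4.2]{Hor90}.
\end{prf}

\section{Equivalences of Holomorphic and Continuous Bundles}

Throughout this section, $G$ is a connected regular complex Fr\'echet--Lie
group. We first construct the scales mentioned in the introduction and
solve the $\db$-equation locally with values in a scale. This leads to the
solution of the additive Cousin problem in admissible bundles, from which we
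derive an approximation theorem and Cartan's lemma. The main theorems follow
at the end.

\begin{definition}[Scale]\label{def:scale}
A \emph{scale} in a Fr\'echet space is an increasing family $(B_s)_{s\ge0}$
of disks such that each $v\in B_s$ has an expansion
\begin{equation}\label{eqn:expansion}
v=\sum_{N=0}^\infty v_N\quad\text{with}\quad v_N\in e^{N(s-t)}B_t\
\text{ for all }N\text{ and all }t\ge0 .
\end{equation}
If $(B_s)$ is a scale and $m$ is a positive integer, then $(e^{ms}B_s)$ is
again a scale, as one sees by shifting the index $N$ by $m$.
\end{definition}

\begin{lemma}[Scales from Regularity]\label{lem:scale}
Let $E$ be as in \eqref{eqn:E} and $M\se E$ be compact. Let
$g_j\colon\ol{D}_j\times Z\to G$ be finitely many smooth maps, where the
$\ol D_j$ are closed Euclidean balls. Then there is a scale in $E$ with $M\se
B_0$ and
\[
g_j(x,\cdot)\,B_s\se B_{s+1}\quad\text{for all $j$, $x\in\ol D_j$ and
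$s\ge0$.}
\]
\end{lemma}

\begin{prf}
For $\xi\in\cV:=C^\infty([0,1]\times Z,\fg)$ and $v\in E$ put
$(R(\xi)v)(z):=\evol(\xi(\cdot,z))\,v(z)$. Composition with a smooth map is
continuous on spaces of smooth functions, and $\evol$ is holomorphic.
Therefore we have a continuous map
\begin{equation}\label{eqn:entire}
\cV\times E\to\cO(\C,E),\qquad(\xi,v)\mapsto\big(\lambda\mapsto
R(\lambda\xi)v\big).
\end{equation}

As $G$ is connected and $\ol D_j\times Z$ is convex, there is a smooth
homotopy from the constant map $1$ to $g_j$ that is stationary near both
ends. Taking logarithmic derivatives in the homotopy parameter $t$, we obtain
a compact set $\Xi\se\cV$ of functions vanishing near $t=0$ and $t=1$ such
that each $g_j(x,\cdot)$ acts as $R(\xi)$ for some $\xi\in\Xi$. Let $\cW_0$
be the set of all entire functions
\begin{equation}\label{eqn:words}
\lambda\mapsto R(\lambda\mu_1\xi_1)\cdots R(\lambda\mu_n\xi_n)\,v
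\qquad(n\ge0,\ \xi_i\in\Xi,\ \mu_i\in\C,\ |\mu_i|\le e^{-i},\ v\in M).
\end{equation}

We claim that $\cW_0$ is relatively compact in $\cO(\C,E)$. For $\xi\in\Xi$
define $\xi^{[i]}\in\cV$ by
\[
\xi^{[i]}(t,z):=i(i+1)\,\xi\big(i(i+1)(t-1+\tfrac1i),z\big)\quad\text{for }
1-\tfrac1i\le t\le1-\tfrac1{i+1},
\]
and by $0$ for all other $t$. Since $\evol$ turns concatenations into
products, the function \eqref{eqn:words} equals $\lambda\mapsto
R(\lambda\eta)v$ with $\eta=\sum_i\mu_i\xi_i^{[i]}$. Each continuous seminorm
of $\xi^{[i]}$ grows at most polynomially in $i$, uniformly in $\xi\in\Xi$.
Hence the series $\sum_{i=1}^\infty\mu_i\xi_i^{[i]}$ converges uniformly on
the compact space $\prod_i(\{|\mu_i|\le e^{-i}\}\times\Xi)$. All the $\eta$
thus lie in one compact subset of $\cV$, and the claim follows from the
continuity of \eqref{eqn:entire}.

Let $\cW$ be the closed absolutely convex hull of $\cW_0$, and put
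\[
B_s:=\{h(e^s):h\in\cW\}.
\]
These sets are disks, and $M\se B_0$. For $|\theta|\le1$ and $\xi\in\Xi$, the
continuous linear operators
\[
(\Delta_\theta h)(\lambda):=h(\theta\lambda),\qquad
(\Phi_{\theta,\xi}h)(\lambda):=R(\lambda\theta e^{-1}\xi)\,h(\lambda/e)
\]
map $\cW_0$ into itself, and hence $\cW$ into itself. Using $\Delta_\theta$,
we see that $h(\lambda)\in B_t$ whenever $h\in\cW$ and $|\lambda|\le e^t$. So
the family $(B_s)$ is increasing, and by Cauchy's formula the Taylor
coefficients of $h$ satisfy $h_N\in e^{-Nt}B_t$ for all $t\ge0$. Thus
$h(e^s)=\sum_Ne^{Ns}h_N$ is an expansion as in \eqref{eqn:expansion}.
Finally, for $\theta=e^{-s}$ we have
$R(\xi)h(e^s)=(\Phi_{\theta,\xi}h)(e^{s+1})\in B_{s+1}$.
\end{prf}

\begin{lemma}[Local Solution in a Scale]\label{lem:local}
Let $D'\Subset D$ be concentric open balls in $\C^n$, let $\psi\ge0$ be smooth
and plurisubharmonic near $\ol D$, and let $S\ge1$ be an integer. There is a
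constant $C$, depending only on these data, with the following property. If
$(B_s)$ is a scale in a Fr\'echet space and $f$ is a smooth $\db$-closed
$(0,1)$-form on $D\cap\{\psi<S\}$ whose coefficients at $x$ lie in
$B_{\psi(x)}$, then there is a smooth function $u$ on $D'\cap\{\psi<S-1\}$
with
\[
\db u=f\quad\text{and}\quad u(x)\in C\,B_{\psi(x)+7}\ \text{ for all }x.
\]
\end{lemma}

\begin{prf}
The letter $C$ stands for constants that depend only on $D,D',\psi,S$. Choose
balls $D'\Subset D_2\Subset D_1\Subset D$. For $1\le j\le S$, the coefficients
of $f$ lie in $B_j$ on the pseudoconvex set $D\cap\{\psi<j\}$. Lemma
\ref{lem:classical}(a) gives smooth solutions
\[
u_j\colon D_1\cap\{\psi<j-1\}\to CB_j
\]
of $\db u_j=f$. For $j<S$, the difference $h_j:=u_{j+1}-u_j$ is holomorphic on
the domain of $u_j$ and has values in $CB_{j+1}$.

Fix a smooth non-increasing function $\chi$ that equals $1$ on $(-\infty,-4]$
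and $0$ on $[-3,\infty)$. Put $\chi_j:=\chi(\psi-j)$ for $0\le j<S$, so that
$\chi_0=0$, and put $\chi_S:=1$. On $D'\cap\{\psi<S-1\}$ we form the convex
combination
\[
U:=\sum_{j=1}^S(\chi_j-\chi_{j-1})u_j=u_S-\sum_{j=1}^{S-1}\chi_jh_j ,
\]
where products with cut-off functions are extended by zero. If $u_j$ has a
non-zero coefficient at $x$, then $\chi_{j-1}(x)<1$, and so $j<\psi(x)+5$.
Hence $U(x)\in CB_{\psi(x)+5}$. It now suffices to find, for $1\le j<S$, a
smooth function $w_j$ on $D'$ with
\begin{equation}\label{eqn:wj}
\db w_j=\db(\chi_jh_j)\quad\text{and}\quad w_j(x)\in CB_{\psi(x)+7},
\end{equation}
because $u:=U+\sum_jw_j$ then has the required properties.

Fix $j$. By Lemma \ref{lem:classical}(b), we have $h_j=\sum_kc_kv_k$ on
$D_2\cap\{\psi<j-2\}$ with $v_k\in B_{j+1}$ and $\sum_k\|c_k\|_\infty\le C$.
Expand $v_k=\sum_Nv_{kN}$ according to \eqref{eqn:expansion}. The scalar form
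$g_k:=\db(\chi_jc_k)$ is smooth on $D_2$, is bounded by $C\|c_k\|_\infty$, and
vanishes where $\psi\le j-4$. Lemma \ref{lem:classical}(c) with the weight
$2N\psi$ provides smooth functions $w_{kN}$ on $D_2$ with
\[
\db w_{kN}=g_k,\qquad\int_{D_2}|w_{kN}|^2e^{-2N\psi}\le
C\|c_k\|_\infty^2\,e^{-2N(j-4)} .
\]
Choose $\varepsilon>0$ such that for each $x\in D'$ the ball $b_x$ of radius
$\varepsilon$ about $x$ lies in $D_2$ and $|\psi-\psi(x)|\le1$ on $b_x$. The
Bochner--Martinelli formula, applied to $w_{kN}$ times a cut-off function,
gives
\[
|w_{kN}(x)|\le C\Big(\|w_{kN}\|_{L^2(b_x)}+\sup_{b_x}|g_k|\Big)\le
C\|c_k\|_\infty\,e^{N(\psi(x)-j+5)} .
\]
For the second summand we have used that $g_k$ vanishes on $b_x$ unless
$\psi(x)-j+5\ge0$. Taking $s=j+1$ and $t=\psi(x)+7$ in \eqref{eqn:expansion},
we obtain
\[
w_{kN}(x)\,v_{kN}\in C\|c_k\|_\infty\,e^{-N}B_{\psi(x)+7}.
\]
So $w_j:=\sum_{k,N}w_{kN}v_{kN}$ converges uniformly on $D'$ and satisfies the
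estimate in \eqref{eqn:wj}. The series $\chi_jh_j=\sum_{k,N}\chi_jc_kv_{kN}$
converges uniformly as well, since $v_{kN}\in e^{-N}B_{j+2}$. Consequently,
$\chi_jh_j-w_j=\sum_{k,N}(\chi_jc_k-w_{kN})v_{kN}$ is holomorphic. This shows
that $w_j$ is smooth and proves \eqref{eqn:wj}.
\end{prf}

\begin{remark}[Outline of the Argument]
The loss of $7$ in Lemma \ref{lem:local} does not depend on $\psi$, and the
constant $C$ does not depend on the scale. We exploit this as follows.
\begin{itemize}
\item A $\db$-closed form is made to vanish on one small set after the other.
Each step raises the weight $\psi$ by $8$, but we may lower it at will where
the form has been removed, provided that it stays plurisubharmonic.
\item If $\psi$ is convex enough, one round through a finite cover lowers the
weight by $1$. In the scale $(e^{ms}B_s)$ this gains the factor $e^{-m}$,
which outweighs all constants, so the rounds can be iterated.
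\item The multiplicative problems are then differentiated along a path. The
resulting linear problems are solved in a twisted bundle, and regularity is
used a second time to integrate the solutions.
\end{itemize}
\end{remark}

\begin{proposition}[Additive Splitting]\label{prop:cousin}
Let $\cE$ be an admissible bundle near a Stein compactum $L$, and let
$(v_{\alpha\beta})$ be a $1$-cocycle of holomorphic sections of $\cE$ on an
open cover $(U_\alpha)$ of a neighborhood of $L$. Then there are a
neighborhood $\Omega$ of $L$ and holomorphic sections $s_\alpha$ on
$U_\alpha\cap\Omega$ with $v_{\alpha\beta}=s_\beta-s_\alpha$.
\end{proposition}

\begin{prf}
We work on a Stein neighborhood of $L$ on which all data are defined. A
partition of unity gives smooth sections $\sigma_\alpha$ with
$v_{\alpha\beta}=\sigma_\beta-\sigma_\alpha$, and the forms
$\db\sigma_\alpha$ combine to a $\db$-closed $\cE$-valued form $f_0$.

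Let $\varphi$ be a smooth strictly plurisubharmonic exhaustion function with
$\varphi<0$ on $L$. Choose concentric coordinate balls $D_i'\Subset D_i$,
$1\le i\le J$, such that the $D_i'$ cover $\{\varphi\le0\}$, and such that the
coordinates and one of the defining trivializations of $\cE$ exist near $\ol
D_i$. We refer to these as the $i$-th chart. Choose $\chi_i,\theta_i\in
C_c^\infty(D_i',[0,1])$ such that $\sum_i\chi_i\ge1$ on $\{\varphi\le0\}$ and
$\theta_i=1$ on an open set $O_i\supseteq\supp\chi_i$. For $0\le k\le J$ put
\[
\psi_k:=S+\Lambda\varphi+8k-(8J+1)(\chi_1+\dots+\chi_k),\qquad
\Omega_k:=\{\psi_k<S\}.
\]
Here $\Lambda>0$ is so large that all $\psi_k$ are plurisubharmonic and
$\Omega:=\{\Lambda\varphi<-8J\}$ contains $L$. The positive integer $S$ is
then taken so large that all $\psi_k\ge0$. Each $\Omega_k$ is covered by the
$D_i$. We have $\Omega_0=\{\varphi<0\}$ and
\begin{equation}\label{eqn:weights}
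\psi_J\le\psi_0-1\ \text{ on }\Omega_0,\qquad
\psi_{k-1}+8<S\ \text{ on }\Omega\ \text{ for }1\le k\le J .
\end{equation}
In particular, $\Omega_0\se\Omega_J$.

Cover the compact sets $\ol D_i\cap\ol D_j$ by finitely many small closed
balls. Lemma \ref{lem:scale} yields a scale such that $B_0$ contains the
coefficients of $f_0$ on $\ol D_i$ in the $i$-th chart for all $i$, and such
that the transition functions at points of $\ol D_i\cap\ol D_j$ map $B_s$ into
$B_{s+1}$. Both properties persist if we replace $B_s$ by $e^{ms}B_s$. We may
therefore assume in addition that
\begin{equation}\label{eqn:gain}
B_s\se e^{-m}B_{s+1},
\end{equation}
where the integer $m$ will be fixed below. Let $\mathcal F_k$ be the set of
smooth $\db$-closed $\cE$-valued $(0,1)$-forms on $\Omega_k$ whose
coefficients in the $i$-th chart lie in $B_{\psi_k(x)}$, for all $i$ and all
$x\in D_i\cap\Omega_k$. Then $f_0\in\mathcal F_0$. All constants in what
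follows are independent of the scale, and hence of $m$.

\begin{itemize}
\item \emph{One step.} Let $f\in\mathcal F_{k-1}$ and
$\Omega':=\{\psi_{k-1}<S-1\}$. Lemma \ref{lem:local}, applied in the $k$-th
chart, gives a solution of $\db u=f$ on $D_k'\cap\Omega'$. Its value at $x$
lies in $CB_{\psi_{k-1}(x)+8}$ in every chart with $x\in D_i$. The section
$\theta_ku$ extends by zero to $\Omega'$, and the form
\[
f':=f-\db(\theta_ku)=(1-\theta_k)f-u\,\db\theta_k
\]
vanishes on $O_k\cap\Omega'$. It thus extends by zero to a smooth closed form
on $\Omega'\cup O_k$. At a point $x\in\Omega_k\setminus O_k$ we have
$\psi_k(x)=\psi_{k-1}(x)+8$, so that $x\in\Omega'$. It follows that $f'$ is
defined on all of $\Omega_k$ and lies in $C'\mathcal F_k$ for a constant $C'$.

\item \emph{One round.} Starting from $f\in\mathcal F_0$, perform the steps
$k=1,\dots,J$. In view of \eqref{eqn:weights}, we obtain a constant $C_*$, a
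form $f^*\in C_*\mathcal F_J$ and a smooth section $u^*$ on $\Omega$, with
values in $C_*B_S$ in every chart, such that $f=f^*+\db u^*$ on $\Omega$. By
\eqref{eqn:weights} and \eqref{eqn:gain}, the restriction of $f^*$ to
$\Omega_0$ lies in $C_*e^{-m}\mathcal F_0$. We now fix $m$ with
$C_*e^{-m}\le\frac12$.

\item \emph{Iteration.} Repeating the round, we find $f_\nu\in2^{-\nu}\mathcal
F_0$ and smooth sections $u_\nu$ on $\Omega$, with values in $2^{-\nu}C_*B_S$
in every chart, such that $f_\nu=f_{\nu+1}+\db u_\nu$ on $\Omega$.
\end{itemize}
The series $u:=\sum_\nu u_\nu$ converges uniformly on $\Omega$, and $f_\nu\to0$
uniformly. After composing with a linear functional in a chart, we get $\db
u=f_0$ in the sense of distributions. Hence the sections
$s_\alpha:=\sigma_\alpha-u$ are holomorphic, and they split the cocycle.
\end{prf}

\begin{proposition}[Linear Approximation]\label{prop:runge}
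Let $Q\se Q'$ be boxes, $K=X\cap Q$ and $L=X\cap Q'$, and let $\cE$ be an
admissible bundle near $L$. Then every holomorphic section of $\cE$ near $K$ is
a uniform limit on $K$ of holomorphic sections near $L$.
\end{proposition}

\begin{prf}
We use Oka's device of adding a variable. Since $Q$ is cut out of $Q'$ by
finitely many half-spaces, it suffices by induction to treat the case
$K=L\cap\{|f|\le1\}$, where $f$ is the exponential of an affine function. Let
$\cE$ be defined on $U\supseteq L$, and let $s$ be a holomorphic section on an
open set $W$ with $K\se W\se U$. Denote the unit disc by $\D$. The open sets
$U_1:=W\times\C$ and $U_2:=\{(x,w)\in U\times\C:w\ne f(x)\}$ cover the Stein
compactum $L\times\ol\D$. Proposition \ref{prop:cousin}, applied to the
pull-back of $\cE$, gives $s(x)/(w-f(x))=s_2-s_1$. Therefore
\[
\tilde s:=(w-f)s_2=s+(w-f)s_1
\]
is a holomorphic section near $L\times\ol\D$ with $\tilde s(x,f(x))=s(x)$ for
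$x\in K$. Its Taylor series $\sum_N\tilde s_N(x)w^N$ converges uniformly on
$L\times\ol\D$, and the $\tilde s_N$ are holomorphic near $L$. Thus
$s=\sum_Nf^N\tilde s_N$ uniformly on $K$.
\end{prf}

\begin{definition}[Gauge Path]\label{def:gaugePath}
Let $P$ be a holomorphic principal $G$-bundle, $Y=[0,1]^k$ with $k\ge0$, and
$Y_0\se Y$ closed. A \emph{gauge path} with parameters $(Y,Y_0)$ is a smooth
family $c_t(y)$, $(t,y)\in[0,1]\times Y$, of holomorphic automorphisms of $P$
over an open set, which is the identity if $t=0$ or $y\in Y_0$.

Let $\cE_P$ be the admissible bundle with $F=\fg$, $Z=[0,1]\times Y$ and
$Z_0=[0,1]\times Y_0$ that is defined by the transition functions of $P$. The
logarithmic derivative with respect to $t$ commutes with conjugation. By
Definition \ref{def:regular}, it is therefore a bijection $c\mapsto\delta c$
from the gauge paths over an open set onto the holomorphic sections of $\cE_P$
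over this set.
\end{definition}

\begin{proposition}[Cartan's Lemma and Approximation]\label{prop:cartan}
\mbox{}
\begin{enumerate}
\item[\upshape(a)] Let $L_1,L_2$ be compact sets whose union is a Stein
compactum, and let $P$ be defined near $L_1\cup L_2$. For every gauge path $c$
near $L_1\cap L_2$ there are gauge paths $a$ near $L_1$ and $b$ near $L_2$, with
the same parameters, such that $a=bc$ near $L_1\cap L_2$.
\item[\upshape(b)] Let $K\se L$ be as in Proposition \ref{prop:runge}, and let
$P$ be defined near $L$. Every gauge path near $K$ is a uniform limit on
$[0,1]\times Y\times K$ of gauge paths near $L$.
\end{enumerate}
\end{proposition}

\begin{prf}
(a) Choose neighborhoods $U_i$ of $L_i$ in the domain of $P$ such that $c$ is
defined on $U_1\cap U_2$. Glue $\cE_P|_{U_2}$ to $\cE_P|_{U_1}$ by the map
$\beta\mapsto\Ad(c)^{-1}\beta$. The result is an admissible bundle over $U_1\cup
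U_2$. Proposition \ref{prop:cousin}, applied to this bundle, gives holomorphic
sections $\alpha$ near $L_1$ and $\beta$ near $L_2$ of $\cE_P$ with
$\alpha-\Ad(c)^{-1}\beta=\delta c$. Let $a$ and $b$ be the gauge paths with
$\delta a=\alpha$ and $\delta b=\beta$. Then $\delta(bc)=\delta a$ by
\eqref{eqn:product}, and so $a=bc$.

(b) Approximate $\delta c$ by means of Proposition \ref{prop:runge}, and use the
continuity of $(t,\xi)\mapsto\gamma_\xi(t)$.
\end{prf}

\begin{proposition}[Deformation over Boxes]\label{prop:boxes}
Let $K=X\cap Q$ for a box $Q$, and let $P,P'$ be holomorphic principal
$G$-bundles near $K$. Let $\sigma(y)$, $y\in Y=[0,1]^k$, be a smooth family of
smooth equivalences $P\to P'$ near $K$ which are holomorphic for $y$ near
$\partial Y$. Then there is a smooth homotopy near $K$, stationary for $y$ near
$\partial Y$, from $\sigma$ to a family of holomorphic equivalences.
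\end{proposition}

\begin{prf}
We argue by induction on $\dim Q$, for all $k\ge0$ at once. All homotopies are
smooth and stationary for $y$ near $\partial Y$. Before concatenating them, we
reparametrize them so that they are stationary near both ends.

If $\dim Q=0$, we may assume that $K=\{x_0\}$, that both bundles are trivial
and that $\sigma$ is a $G$-valued function of $(y,x)$. Let $\kappa$ be a
holomorphic chart of $G$ with convex image and $\kappa(1)=0$. For $x$ near
$x_0$, the element $\sigma(y,x_0)^{-1}\sigma(y,x)$ lies in its domain for all
$y$. Take a smooth function $\chi\colon Y\to[0,1]$ that equals $1$ near
$\partial Y$ and vanishes whenever $\sigma(y)$ is not holomorphic. Then the
required homotopy is
\[
\sigma(y,x_0)\cdot\kappa^{-1}\Big(\big(1-t+t\chi(y)\big)\,
\kappa\big(\sigma(y,x_0)^{-1}\sigma(y,x)\big)\Big).
\]

Now let $\dim Q>0$, and let $r$ be a real coordinate that is not constant on
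$Q$. Call a compact subset of $K$ \emph{good} if the desired homotopy of
$\sigma$ exists near it. Each slice $K\cap\{r=\text{const}\}$ is good by the
induction hypothesis, and hence so is a slab around it. By compactness there is
a partition $r_0<\dots<r_p$ of $r(Q)$ such that all sets $K\cap\{r_i\le r\le
r_{i+1}\}$ are good. It remains to show that if
\[
L_1:=K\cap\{r\le r_i\}\quad\text{and}\quad L_2:=K\cap\{r_i\le r\le r_{i+1}\}
\]
are good, then so is their union. For $j=1,2$, let $h^j$ be a homotopy near
$L_j$ from $\sigma$ to a holomorphic family $\sigma^j$. We write $*$ for
concatenation, and $\simeq$ for homotopy with fixed ends near the slice $L_1\cap
L_2$.

\begin{itemize}
\item The reverse of $h^1$, followed by $h^2$, is a family near $L_1\cap L_2$
with parameters in $[0,1]\times Y$. It is holomorphic near the boundary of this
cube. By the induction hypothesis there is a path $\tau$ of holomorphic families
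from $\sigma^1$ to $\sigma^2$ with $h^1*\tau\simeq h^2$.

\item The automorphisms $c_t:=\tau_t(\sigma^1)^{-1}$ form a gauge path of $P'$
with parameters $(Y,Y_0)$, where $Y_0$ is a closed neighborhood of $\partial Y$.
Write $a=bc$ as in Proposition \ref{prop:cartan}(a). The homotopies $a_th^1_t$
near $L_1$ and $b_th^2_t$ near $L_2$ start at $\sigma$. They end at holomorphic
families which agree near $L_1\cap L_2$, because $a_t\sigma^1=b_t\tau_t$.

\item The diagonal of a square is homotopic to a path along two of its sides.
Applying this to the squares $a_sh_t^1$, $b_s\tau_t$ and $b_sh^2_t$, we find
\[
(a_th^1_t)\simeq h^1*(a_t\sigma^1)=h^1*(b_t\tau_t)\simeq
h^1*\tau*(b_t\sigma^2)\simeq h^2*(b_t\sigma^2)\simeq(b_th_t^2).
\]
By cutting off this homotopy, we change $(a_th_t^1)$ into a homotopy near $L_1$
with the same ends that agrees with $(b_th_t^2)$ near $L_1\cap L_2$.
\end{itemize}
The two homotopies now combine to one near $L_1\cup L_2$, so this set is good.
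\end{prf}

\begin{theorem}[Holomorphic Structures on Continuous Bundles]\label{thm:bundles}
Every continuous principal $G$-bundle over the Stein manifold $X$ is equivalent
to a holomorphic one.
\end{theorem}

\begin{prf}
By Proposition \ref{prop:smoothing}(a), we may start from a smooth bundle $P$.
We first note the following.
\begin{itemize}
\item[$(*)$] If $\mathcal J$ and $\mathcal J'$ are holomorphic structures on $P$
near $X\cap Q$, then $h^*\mathcal J'=\mathcal J$ near $X\cap Q$ for some smooth
automorphism $h$ of $P$ over all of $X$.
\end{itemize}
Indeed, Proposition \ref{prop:boxes} with $k=0$ deforms the identity
$(P,\mathcal J)\to(P,\mathcal J')$ into a holomorphic equivalence, and we obtain
$h$ by cutting off this homotopy.

Next we show by induction on $\dim Q$ that $P$ has a holomorphic structure near
$X\cap Q$. For $\dim Q=0$ this follows from local triviality. For $\dim Q>0$, the
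induction hypothesis yields a partition into slabs, as in the preceding proof,
with a holomorphic structure near each slab. We add one slab at a time. By $(*)$,
the structure near the new slab can be made to agree with the one already
constructed near their common slice, and then the two combine.

We thus have holomorphic structures $\mathcal J_\nu$ near the sets $K_\nu$. Using
$(*)$ once more, we arrange successively that $\mathcal J_{\nu+1}=\mathcal J_\nu$
near $K_\nu$. The restrictions to the interiors of the $K_\nu$ then define a
holomorphic structure over $X$.
\end{prf}

\begin{theorem}[Deforming Continuous Bundle Equivalences]\label{thm:equivalences}
Let $P$ and $P'$ be holomorphic principal $G$-bundles over the Stein manifold
$X$. Then every continuous equivalence $P\to P'$ is homotopic to a holomorphic
one.
\end{theorem}

\begin{prf}
The group $G$ is metrizable and locally homeomorphic to a Fr\'echet space, so its
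topology comes from a complete metric. Fix a locally finite family of compact sets
whose interiors cover $X$, together with trivializations of $P$ and $P'$ near each
of them. We measure the uniform distance of two equivalences over a compact set in
these trivializations.

By Proposition \ref{prop:smoothing}(b), we may start from a smooth equivalence
$\sigma_0$. Suppose that $\sigma_\nu$ is a smooth equivalence over $X$ which is
holomorphic near $K_\nu$. We construct a homotopy from $\sigma_\nu$ to a smooth
equivalence $\sigma_{\nu+1}$ such that
\begin{enumerate}
\item[(a)] $\sigma_{\nu+1}$ is holomorphic near $K_{\nu+1}$, and
\item[(b)] the homotopy stays within distance $2^{-\nu}$ of $\sigma_\nu$ over
$K_\nu$.
\end{enumerate}
Proposition \ref{prop:boxes} with $k=0$ gives a homotopy $h$ near $K_{\nu+1}$ from
$\sigma_\nu$ to a holomorphic equivalence, which we take stationary near both ends.
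For $\nu=0$ we simply cut it off. For $\nu>0$ we apply Proposition \ref{prop:boxes}
with $k=1$ to the family $(h_t)$ near $K_\nu$, and cut off the resulting
deformation. We may thus assume that all $h_t$ are holomorphic on a fixed
neighborhood of $K_\nu$. Then $c_t:=h_t\sigma_\nu^{-1}$ is a gauge path near
$K_\nu$. By Proposition \ref{prop:cartan}(b), there is a gauge path $\tilde c$ near
$K_{\nu+1}$ so close to $c$ that $\tilde c_t^{\,-1}h_t$ satisfies (b). This
homotopy starts at $\sigma_\nu$ and ends at a holomorphic equivalence near
$K_{\nu+1}$. Cutting it off completes the step.

Run the $\nu$-th homotopy on the interval $[1-2^{-\nu},1-2^{-\nu-1}]$. By (b), the
resulting homotopy extends continuously to $t=1$. Its end is the locally uniform
limit of the $\sigma_\nu$, which is holomorphic by (a).
\end{prf}

\begin{corollary}[Oka--Grauert Principle]\label{cor:main}
Let $X$ be a Stein manifold and $G$ a connected regular complex Fr\'echet--Lie
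group. Denote by $\cO^G$ and $\mathcal C^G$ the sheaves of holomorphic and of
continuous $G$-valued functions. Then the natural map $\check
H^1(X,\cO^G)\to\check H^1(X,\mathcal C^G)$ is bijective.
\end{corollary}

\begin{prf}
It is surjective by Theorem \ref{thm:bundles} and injective by Theorem
\ref{thm:equivalences}.
\end{prf}

\section{Consequences and Counterexamples}

We first state what the preceding section yields for vector bundles and for
disconnected groups. Then we show that Corollary \ref{cor:main} breaks down if one
omits regularity, connectedness or metrizability.

\begin{corollary}[Theorem B for Associated Bundles]
Let $G$ be a connected regular complex Fr\'echet--Lie group, $F$ a $G$-module and
$P$ a holomorphic principal $G$-bundle over a Stein manifold $X$. Then the sheaf of
holomorphic sections of $P\times_GF$ has vanishing first cohomology.
\end{corollary}

\begin{prf}
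The bundle is admissible with $Z$ a point. By Proposition \ref{prop:cousin}, a
given cocycle has a splitting $s^\nu$ near each $K_\nu$. The difference
$s^{\nu+1}-s^\nu$ is a holomorphic section near $K_\nu$. Fix an increasing defining
sequence of seminorms on $F$, and trivializations as in the proof of Theorem
\ref{thm:equivalences}. By Proposition \ref{prop:runge}, we can successively
subtract from $s^{\nu+1}$ a holomorphic section near $K_{\nu+1}$ so that the
difference is at most $2^{-\nu}$ on $K_\nu$ in the $\nu$-th seminorm. Then the
$s^\nu$ converge to a splitting over $X$.
\end{prf}

\begin{corollary}[Disconnected Groups]
Let $G$ be any regular complex Fr\'echet--Lie group and $X$ a Stein manifold. Every
continuous section of a holomorphic principal $G$-bundle over $X$ is homotopic to a
holomorphic section. In particular, topologically trivial bundles are
holomorphically trivial, and every continuous map $X\to G$ is homotopic to a
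holomorphic map.
\end{corollary}

\begin{prf}
The identity component $G_0$ is regular. If $\sigma$ is a continuous section, then
the open subset $\sigma(X)\cdot G_0$ is a holomorphic principal $G_0$-bundle, and
$\sigma$ is a continuous equivalence from the trivial bundle to it. So Theorem
\ref{thm:equivalences} applies.
\end{prf}

\begin{remark}[Propagation of Smallness]\label{rem:small}
Let $D\se\C$ be open and connected, $\Delta\se D$ be open and non-empty, $\tau\in
D$ and $M>0$. Then there is an $\varepsilon=\varepsilon(D,\Delta,\tau,M)>0$ such
that every holomorphic function with $|f|\le M$ on $D$ and $|f|\le\varepsilon$ on
$\Delta$ satisfies $|f(\tau)|<\frac12$. This follows from Montel's theorem and the
identity theorem.
\end{remark}

\begin{remark}[Continuous Inverse Algebras]
A unital locally convex algebra with jointly continuous multiplication is a
\emph{continuous inverse algebra} if its unit group is open and the inversion is
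continuous. The unit group of a complex continuous inverse algebra is a complex Lie
group \cite{Glo02}.
\end{remark}

\begin{theorem}[Failure without Regularity]\label{thm:cia}
There is a Fr\'echet continuous inverse algebra $A=\C1\oplus\fn$, where $\fn$ is a
closed ideal and $A^\times=\C^\times\times G$ with $G=1+\fn$, such that some
holomorphic principal $G$-bundle over $\C$ is not holomorphically trivial. Hence the
Oka--Grauert principle fails for $A^\times$ and for the group $G$, which is
biholomorphic to a Fr\'echet space.
\end{theorem}

\begin{prf}
\emph{Subspaces of the free algebra.} Let $T=\bigoplus_{l\ge1}T^l$ be the free
associative algebra without unit on two letters $x,y$. Put $V_j:=0$ for $j<0$ and
$V_0:=T^1$. For $j\ge0$, let $V_{j+1}$ be the span of all products $uv$ and all
powers $u^n$, where $u,v\in V_j$ and $n\ge1$. Suppose that $V_j$ is graded, and
choose a homogeneous basis. By polarization, $V_{j+1}$ is spanned by the products of
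two basis elements and the symmetrized products of arbitrarily many. So $V_{j+1}$ is
graded, and the series $H_j(t):=\sum_l\dim(V_j\cap T^l)\,t^l$ satisfy
\[
H_{j+1}(t)\le H_j(t)^2+\prod_{l\ge1}(1-t^l)^{-\dim(V_j\cap T^l)}\qquad(0<t<1).
\]
By induction, $H_j(t)$ is finite for all $j$ and all $0<t<1$. As $\dim T^l=2^l$,
there is for each $k\ge1$ an $l_k$ with $T^{l_k}\not\se V_k$. Let $\fn_k$ be the
quotient of $T$ by the words of length greater than $l_k$, and denote the image of
$V_j$ in $\fn_k$ again by $V_j$. Then $\fn_k$ is a finite-dimensional nilpotent
algebra, and $V_k\ne\fn_k$. We equip $\C1\oplus\fn_k$ with the $\ell^1$-norm
$|\cdot|$ for the basis of words, which is submultiplicative.

\emph{The algebra.} Let $W_k\ge1$ be numbers, to be chosen later, and put
\[
\|u\|_{k,m}:=|u|+W_k\dist(u,V_{k-m})\qquad(u\in\fn_k,\ m=0,1,2,\dots).
\]
Let $u',v'$ be points of $V_{k-m-1}$ nearest to $u,v$. Then $|u'|\le2|u|$, the
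elements $u'v'$ and $(u')^n$ lie in $V_{k-m}$, and
\[
|uv-u'v'|\le|u-u'|\,|v|+2|u|\,|v-v'|,\qquad|u^n-(u')^n|\le n(2|u|)^{n-1}|u-u'| .
\]
This gives
\begin{equation}\label{eqn:cia}
\|uv\|_{k,m}\le2\|u\|_{k,m+1}\|v\|_{k,m+1},\qquad
\|u^n\|_{k,m}\le\big(4\|u\|_{k,m+1}\big)^n .
\end{equation}
Let $\fn$ consist of all $u\in\prod_k\fn_k$ with $\lim_k\|u_k\|_{k,m}=0$ for each
$m$. With the norms $p_m(u):=\sup_k\|u_k\|_{k,m}$ it is a Fr\'echet space, and its
multiplication is continuous by \eqref{eqn:cia}. For $u\in\fn$, all components are
nilpotent and almost all of them are small in $\|\cdot\|_{k,m+1}$. So \eqref{eqn:cia}
shows that $p_m(u^n)^{1/n}\to0$. The geometric and the exponential series therefore
converge at each point of $\fn$. Thus $G=1+\fn$ is a group, and
$A^\times=\C^\times\times G$ is open in $A=\C1\oplus\fn$. The estimate
$p_m((1-u)^{-1}-1)\le\sum_{n\ge1}(4p_{m+1}(u))^n$ shows that the inversion is
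continuous at $1$, and hence everywhere. So $A$ is a continuous inverse algebra and
$G$ is a complex Lie group.

\emph{The bundle.} The sequences $\mathbf x:=(x/k)_k$ and $\mathbf y:=(y/k)_k$ belong
to $\fn$, because $x,y\in V_{k-m}$ for $k\ge m$. Write $\C\setminus\{0,1\}=\D/\Gamma$,
where $\Gamma$ is freely generated by two simple loops around $0$ and $1$. Let
$\rho\colon\Gamma\to G$ send these loops to $\exp\mathbf x$ and $\exp\mathbf y$. The
components $\rho_k$ of $\rho$ do not depend on the weights. On a punctured disc about
$0$, the flat bundle $\D\times_\rho G$ has a holomorphic section, given by the
multivalued function $\exp\big(\frac{\log z}{2\pi i}\mathbf x\big)$, and similarly at
$1$. It therefore extends to a holomorphic principal $G$-bundle $P$ over $\C$.

\emph{The weights.} The span of $\rho_k(\Gamma)$ is a unital algebra containing the
logarithms $x/k$ and $y/k$, so it is all of $\C1\oplus\fn_k$. Hence there are
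$\gamma_k\in\Gamma$ and a linear functional $\lambda_k$ on $\C1\oplus\fn_k$ that
vanishes on $\C1\oplus V_k$ and satisfies $\lambda_k(\rho_k(\gamma_k))=1$. Fix a disc
$\Delta\Subset\D$ that contains $0$ and its images under the two generators. Then
there is a finite set $\Gamma_k\se\Gamma$, containing $1$ and $\gamma_k$, for which
$D_k:=\Gamma_k\Delta$ is connected. Put $M_k:=\max_{\gamma\in\Gamma_k}|\rho_k(\gamma)|$.
With the notation of Remark \ref{rem:small}, we choose $W_k$ so large that
\[
k\|\lambda_k\|/W_k\le\varepsilon\big(D_k,\Delta,\gamma_k(0),k\|\lambda_k\|M_k\big).
\]

\emph{Non-triviality.} A holomorphic section of $P$ would give a holomorphic map
$\Phi\colon\D\to G$ with $\Phi(\gamma\tau)=\rho(\gamma)\Phi(\tau)$. After multiplying
by a constant from the right, we may assume that $\Phi(0)=1$. Choose
$k\ge1+\sup_\Delta p_0(\Phi-1)$, and consider $f:=\lambda_k\circ\Phi_k$. On $\Delta$
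we have $|\Phi_k|\le k$ and $\dist(\Phi_k-1,V_k)\le k/W_k$. Therefore $|f|\le
k\|\lambda_k\|/W_k$ on $\Delta$, and $|f|\le k\|\lambda_k\|M_k$ on $D_k$ by
equivariance. The choice of $W_k$ gives $|f(\gamma_k(0))|<\frac12$. But
$f(\gamma_k(0))=\lambda_k(\rho_k(\gamma_k))=1$, a contradiction.

So $P$ is not holomorphically trivial, although it is topologically trivial because
$\C$ is contractible. The induced $A^\times$-bundle is not holomorphically trivial
either, since $G$ is a direct factor of $A^\times$.
\end{prf}

Connectedness is not needed for Banach--Lie groups. That it matters here reflects the
failure of Theorem B for Fr\'echet vector bundles, which was recalled in the
introduction. We include a direct example.

\begin{proposition}[Failure without Connectedness]
There is a regular complex Fr\'echet--Lie group $G=E\rtimes\Z$, with $E$ a Fr\'echet
space, and there are two holomorphic principal $G$-bundles over $\C/\Z$ that are
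continuously but not holomorphically equivalent.
\end{proposition}

\begin{prf}
Put $D:=\Z+\D$. For $k\ge1$ choose $W_k\ge2k$ with $k/W_k\le\varepsilon(D,-k+\D,k,k)$.
For $m\ge0$ and $n\in\Z$, let $w_m(k,n):=W_k$ if $|n|\ge k-m$, and $w_m(k,n):=1$
otherwise. Let $E$ be the Fr\'echet space of all complex families $(v_{k,n})$ for which
each $p_m(v):=\sup w_m(k,n)|v_{k,n}|$ is finite. The shift $(Tv)_{k,n}:=v_{k,n+1}$
satisfies $p_m(T^{\pm1}v)\le p_{m+1}(v)$. It defines a Lie group $G=E\rtimes\Z$ of affine
transformations of $E$, which is regular because its identity component is $E$.

Define $h\in E$ by $h_{k,0}:=1$ and $h_{k,n}:=0$ for $n\ne0$. Let $P_s$ be the flat
bundle over $\C/\Z$ with monodromy $v\mapsto Tv+sh$. Since the $P_s$ form a continuous
bundle over $(\C/\Z)\times[0,1]$, the bundles $P_0$ and $P_1$ are continuously
equivalent. The affine bundle associated with $P_0$ has a holomorphic section. If $P_0$
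and $P_1$ were holomorphically equivalent, there would thus be an entire map
$\Phi\colon\C\to E$ with $\Phi(\tau+1)=T\Phi(\tau)+h$.

Choose $k\ge1+\sup_{\D}p_0(\Phi)$ and put $f_n(\tau):=\Phi_{k,n}(\tau-n)$. The functional
equation reads $f_n=f_{n+1}+h_{k,n}$. So $f_n=f_0$ for $n\le0$ and $f_n=f_0-1$ for
$n\ge1$. On $n+\D$ we have $|f_n|\le(k-1)/w_0(k,n)$. It follows that $|f_0|\le k$ on $D$,
that $|f_0|\le k/W_k$ on $-k+\D$, and that $|f_0(k)-1|\le\frac12$. This contradicts the
choice of $W_k$.
\end{prf}

\begin{remark}[Non-Metrizable Groups]
That metrizability is needed already for vector groups goes back to Vogt (see
\cite[Sect.\ 2]{Lem09}). For instance, the locally convex direct sum
$E=\bigoplus_{n\ge1}\C e_n$ is complete, and hence a connected regular Lie group. Its
compact subsets are finite-dimensional, so by the identity theorem a holomorphic map from
a connected open set into $E$ has finite-dimensional range. The Mittag-Leffler problem on
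$\C$ with the principal parts $e_n/(z-n)$ is therefore unsolvable, and $\check
H^1(\C,\cO^E)\ne0$.
\end{remark}

\end{document}
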